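# Limit laws for the empirical Gromov–Wasserstein distance in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit distribution of the empirical Gromov–Wasserstein distance of order two between continuous two- or three-dimensional objects, with no regularization and no surrogate. If the objects are isomorphic, the squared distance fluctuates on the scale $1/n$. The limit is the minimum, over the symmetry group of the object, of an explicit second-order Gaussian chaos. For arbitrary pairs of objects we obtain a $\sqrt n$ limit law centred at the population value. These results yield a test of isomorphism that is valid in finite samples, consistent, and detects perturbations of size $n^{-1/2}$. The proof also gives the null law of the two-sample 2-Wasserstein statistic, and in particular the limit law of quadratic random bipartite matching in the square and the cube.

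## 1. Introduction

Fix $\gamma\in[1,2]$ and put $\omega(z)=|z|^\gamma$. For compactly supported probability measures $\alpha,\beta$ on Euclidean spaces, with set of couplings $\Pi(\alpha,\beta)$, let

$$
D(\alpha,\beta)=\min_{\pi\in\Pi(\alpha,\beta)}Q(\pi),\qquad Q(\pi)=\iint\Delta^2\,d\pi(x,y)\,d\pi(x',y'),\qquad \Delta=\omega(x-x')-\omega(y-y').
$$

For $\gamma=1$, $\frac12\sqrt D$ is Mémoli's Gromov–Wasserstein (GW) distance of order two [1]. For $\gamma=2$, $\sqrt D$ is the $(2,2)$-GW distance. In every case $D$ vanishes exactly when the two metric measure spaces are isomorphic.

Weitkamp, Proksch, Tameling and Munk [2] set out to build statistical inference for object matching on this distance, with objects in $\mathbb R^2$ and $\mathbb R^3$ as the main application. They proved limit laws under the null hypothesis and under the alternative, but only for a lower bound on $D$. That bound can vanish for non-isomorphic objects. We prove both limit laws for $D$ itself.

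### Best previous results

* **Rates.** Convergence rates for empirical GW were proved by Zhang, Goldfeld, Mroueh and Sriperumbudur [3], by Kato and Wang [4], and for general exponents by Leung, Okada and Wong [5].
* **Limit laws for GW.** Rioux, Goldfeld and Kato [6] treat the $(2,2)$ case when at least one measure has finite support, or with entropic regularization. Rioux, Marks, Passeggeri and Goldfeld [7] treat finite spaces. For continuous objects, the tests in [2, 8] use lower bounds.
* **Null laws for $W_2$.** Even for ordinary optimal transport, the null law in dimension $d\ge2$ was posed as an open problem in [9, Section 7, Problem 3]. Ledoux [10] obtained it for smoothed empirical measures. Feng and Mordant [11] ($d=2,3,4$) and Feng [12] ($d\ge5$) recently obtained it for one sample compared with the uniform measure on the flat torus.

To my knowledge, no limit law was known for unregularized GW between two continuous distributions in dimension $d\geq 2$. Nor was one known for the two-sample $W_2$ statistic under the null in these dimensions.

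### Results

Call $\mu=\rho\,dx$ **regular** if it is a probability measure on a set $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, such that:

* $\Omega$ is bounded, open and connected, with Lipschitz boundary and a uniform exterior ball condition. Every bounded convex or $C^2$ domain qualifies.
* $\rho$ is Lipschitz on $\Omega$ and $\inf_\Omega\rho>0$.

Let $G$ be the compact group of Euclidean isometries that preserve $\mu$. Let $L^2_0$ be the space of mean-zero functions in $L^2(\mu)$. For a vector field $b\in L^2(\mu;\mathbb R^d)$ and for $f\in L^2_0$ define

$$
\mathcal E(b)=\iint\big[\nabla\omega(x-x')\cdot(b(x)-b(x'))\big]^2d\mu(x)\,d\mu(x'),
$$

$$
\mathcal B(f)=\Big\{b:\ \int b\cdot\nabla h\,d\mu=\int fh\,d\mu\ \text{ for all }h\in H^1(\Omega)\Big\}.
$$

Lemma 1 shows that

$$
\langle f,Sf\rangle=\min_{b\in\mathcal B(f)}\mathcal E(b)\tag{1}
$$

defines a nonnegative Hilbert–Schmidt operator $S$ on $L_0^2$ with finite-dimensional kernel. Let $\lambda_1\ge\lambda_2\ge\dots>0$ be its nonzero eigenvalues, with orthonormal eigenfunctions $\varphi_j$.

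Throughout, $\mu_n$ and $\nu_m$ are the empirical measures of independent i.i.d. samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_m\sim\nu$. We let $n\to\infty$ with

$$
n\le m\le\infty,\qquad \theta_n=\frac n{n+m}\to\theta,\qquad N=\frac{nm}{n+m}.
$$

The case $m=\infty$ is the one-sample problem, with $\nu_\infty=\nu$ and $N=n$. Let $\xi,\xi'$ be independent isonormal Gaussian processes on $L_0^2(\mu)$ and $L_0^2(\nu)$. When $\nu=\mu$, set

$$
\Xi(g)=\sum_j\lambda_j\Big[\big(\sqrt{1-\theta}\,\xi(\varphi_j)-\sqrt\theta\,\xi'(\varphi_j\circ g)\big)^2-1\Big],\qquad g\in G.
$$

Section 8 shows that $\Xi$ has a continuous version. The statistic $D(\mu_n,\nu_m)$ depends only on the two distance matrices, so under the hypothesis of isomorphism we may take $\nu=\mu$.

**Theorem 1 (GW under the null).** *If $\nu=\mu$ is regular, then*

$$
N\big(D(\mu_n,\nu_m)-\mathbb E D(\mu_n,\nu_m)\big)\ \Rightarrow\ \min_{g\in G}\Xi(g)-\mathbb E\min_{g\in G}\Xi(g),
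$$

*and the variances converge. The limit is nondegenerate. If $G$ is trivial or $\theta=0$, it is $\sum_j\lambda_j(Z_j^2-1)$ with $Z_j$ i.i.d. standard normal.*

**Theorem 2 (Wasserstein under the null).** *Let $\nu=\mu$ be regular. Let $\Lambda_j$ be the nonzero Neumann eigenvalues of $-\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot)$ on $\Omega$. Then*

$$
N\big(W_2^2(\mu_n,\nu_m)-\mathbb EW_2^2(\mu_n,\nu_m)\big)\ \Rightarrow\ \sum_j\frac{Z_j^2-1}{\Lambda_j},
$$

*and the variances converge.*

For example, take two uniform samples of size $n$ in $[0,1]^d$, $d=2,3$. The bipartite matching cost $C_n=\min_{\sigma\in\mathfrak S_n}\sum_i|X_i-Y_{\sigma(i)}|^2$ then satisfies

$$
C_n-\mathbb EC_n\Rightarrow\frac2{\pi^2}\sum_{k\in\mathbb N_0^d\setminus\{0\}}\frac{Z_k^2-1}{|k|^2}.
$$

**Theorem 3 (GW under the alternative).** *Let $\mu,\nu$ be regular, possibly of different dimensions. For each optimal plan $\pi$ of $D(\mu,\nu)$, the cost $c_\pi(x,y)=2\int\Delta^2d\pi(x',y')$ has Kantorovich potentials that are unique up to constants. Let $\psi_\pi,\chi_\pi$ be their centred versions. Then*

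$$
\sqrt N\big(D(\mu_n,\nu_m)-D(\mu,\nu)\big)\Rightarrow\min_{\pi\ \mathrm{optimal}}\big[\sqrt{1-\theta}\,\xi(\psi_\pi)+\sqrt\theta\,\xi'(\chi_\pi)\big].
$$

*In particular, the limit is Gaussian when the optimal plan is unique.*

The centring in Theorem 1 is not explicit, but a test does not need it. Take $K\geq2$ blocks of $n$ observations from each object, and compute $D$ between all pairs of the $2K$ blocks. For a set $A$ of $K$ blocks, let $T(A)$ be the sum of these values between $A$ and its complement. The p-value is the fraction of sets $A$ with $T(A)\ge T(A_0)$, where $A_0$ consists of the blocks from the first object. Fix a level in $[2/\binom{2K}K,1)$ and reject when the p-value is at most that level. For level $5\%$, $K=4$ suffices.

**Corollary 4.** *This test holds its level for every $n$ and is consistent against every fixed non-isomorphic pair. Moreover, let $\mu$ be regular, let $f\in L^2_0$ be bounded with $Sf\ne0$, and let $\nu=(1+tf/\sqrt n)\mu$. Then*

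$$\lim_{t\to\infty}\liminf_{n\to\infty}\mathbb P(\text{reject})=1.$$

The excluded directions, those with $Sf=0$, are infinitesimal rigid motions of $\mu$. Thus in dimension three the test detects perturbations at the parametric scale, although $W_2(\mu_n,\mu)$ is of order $n^{-1/3}$.

All results concern the exact value of $D$. We make no claim about the cost of computing it, or about $d\ge4$.

### Method

The form of the limit is suggested by the linearization ansatz of Caracciolo, Lucibello, Parisi and Sicuro [13]. However, in dimension three the matching cost has size $n^{-2/3}$ and is dominated by microscopic effects, while we need precision $o(1/n)$. In addition, two empirical measures do not have unique dual potentials, and the GW problem is not convex.

We therefore linearize the martingale increments of the cost. A deterministic identity (Lemma 5) gives the response of the cost when a whole sample is moved along a vector field. Exchangeability converts it into the conditional mean response to moving one point. That response determines the increment, by duality (Proposition 6). The errors are small enough because of a higher integrability estimate for optimal displacements (Lemma 4).

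## 2. Conventions and quoted results

We write $\lesssim$ for inequality up to a constant that depends only on the population measures, on $\gamma$, and on the moment order $q$. Exponents denoted $\eta,\eta_1,\eta_2$ do not depend on $q$. The Hardy–Littlewood maximal operator is $\mathcal M$. Besides standard facts on Sobolev spaces and optimal transport, we use the following.

**(F1)** [14, Theorem 1.1]. For regular $\mu$ and every $A>0$,
$$\mathbb P\big(W_\infty(\mu_n,\mu)>n^{-1/3}\log n\big)=O(n^{-A}).$$

**(F2)** [15, Theorem 1.1 and the remark after it]. Let $\Omega$ be as above and let $B$ be a Lipschitz, symmetric, uniformly positive matrix field. Suppose $\Phi$, $\operatorname{curl}\Phi$ and $\operatorname{div}(B\Phi)$ are in $L^2(\Omega)$, and $B\Phi$ has zero normal trace. Then $\|\Phi\|_{H^1}$ is at most a constant times the sum of these three $L^2$ norms. The source treats $d=3$. For $d=2$, apply it to $(\Phi,0)$ on $\Omega\times(0,1)$.

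**(F3)** [16, 17]. For Lipschitz $F$ and $x,y\in\Omega$, with $M=\mathcal M(|\nabla F|1_\Omega)$,
$$|F(x)-F(y)|\lesssim|x-y|\,(M(x)+M(y)).$$
For smooth $\zeta$ on $\mathbb R^d$,
$$|\zeta(x)-\zeta(y)-\nabla\zeta(x)\cdot(x-y)|\lesssim|x-y|^2\big(\mathcal M|\nabla^2\zeta|(x)+\mathcal M|\nabla^2\zeta|(y)\big).$$

**(F4)** [18]. For martingale differences $d_i$ in a Hilbert space and $q\ge2$,
$$\Big\|\sum d_i\Big\|_{L^q(\mathbb P)}\lesssim\Big\|\Big(\sum\mathbb E_{i-1}|d_i|^2\Big)^{1/2}\Big\|_{L^q(\mathbb P)}+\Big(\sum\mathbb E|d_i|^q\Big)^{1/q}.$$
Consequently, draw $k$ vectors without replacement from a list of vectors of norm at most $R$. Their mean differs from the mean of the list by $\lesssim R/\sqrt k$ in $L^q(\mathbb P)$. This uses Hoeffding's comparison with sampling with replacement [19, Theorem 4], whose proof applies to vectors.

**(F5)** Yurinskii's coupling [20, Chapter 10]. Let $U_i$ be independent centred vectors in $\mathbb R^k$, let $\delta>0$, and put $\varepsilon=k\delta^{-3}\sum\mathbb E|U_i|^3$. There is a centred Gaussian vector $Z$ with the covariance of $\sum U_i$ such that
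$$\mathbb P\Big(\Big|\sum U_i-Z\Big|>3\delta\Big)\le C\varepsilon(1+|\log\varepsilon|).$$

Theorems 1 and 2 are proved together. The modifications for Theorem 2 are marked "the Wasserstein case". In that case $G$ is replaced by $\{\mathrm{id}\}$ and $\mathcal E(b)$ by $\int|b|^2d\mu$, so that $\lambda_j=1/\Lambda_j$.

Translate $\mu$ to have mean zero, so that $G\subset O(d)$. View the Lie algebra $\mathfrak g$ of $G$ as a space of skew-symmetric linear vector fields, with a possibly empty basis $(\kappa_a)$.

A **rigid field** is an affine field with skew-symmetric linear part. We need two elementary facts.

**(R1)** Suppose $(x-x')\cdot(w-w')=0$ for all pairs of points in a set of $(x,w)$ whose $x$-projection is dense in $\Omega$. Then $w=b(x)$ on this set, for a rigid field $b$. Indeed, subtracting the equations for $d+1$ affinely independent points $x'$ shows that $w$ is affine in $x$. The equation then forces skew symmetry.

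**(R2)** A rigid field $b$ lies in $\mathcal B(0)$ if and only if $b\in\mathfrak g$. Both conditions say that the flow of $b$ preserves $\mu$.

## 3. The operator $S$

Put $e(x,x')=\nabla\omega(x-x')$, with $e(x,x)=0$. On $L^2(\mu;\mathbb R^d)$, the quadratic form $\mathcal E(b)+\sum_a\langle\kappa_a,b\rangle^2$ is represented by the operator

$$
\mathcal Ab(x)=2\int (e\otimes e)(x,x')\,(b(x)-b(x'))\,d\mu(x')+\sum_a\langle\kappa_a,b\rangle\kappa_a(x).
$$

In the Wasserstein case, $\mathcal A$ is the identity.

**Lemma 1.** *There is a bounded linear map $f\mapsto(b_f,\zeta_f)$ from $L_0^2$ to $H^1(\Omega;\mathbb R^d)\times(H^2(\Omega)\cap L^2_0)$ such that*

$$b_f\in\mathcal B(f),\qquad \mathcal Ab_f=\nabla\zeta_f.$$

*The operator $Sf=\zeta_f$ is self-adjoint, satisfies (1), commutes with $G$, and has finite-dimensional kernel. Moreover $\lambda_j\lesssim j^{-2/3}$, and*

$$
\sum_j\lambda_j^2\varphi_j(x)^2\lesssim1,\qquad\sum_j\lambda_j^2(\varphi_j(x)-\varphi_j(x'))^2\lesssim|x-x'|.\tag2
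$$

*Proof.* Write $\mathcal Ab=Ab-\mathcal Kb$, where $A(x)=2\int e\otimes e\,d\mu(x')$. In the Wasserstein case take $A=I$ and $\mathcal K=0$. The kernel $e\otimes e$ is bounded. Its gradient is $O(1/|x-x'|)$, which is integrable because $d\ge2$. Hence $A$ is Lipschitz and $\mathcal K:L^2\to H^1$ is bounded. In particular $\mathcal K$ is compact on $L^2$. Since $\mu$ has a density, $A$ is uniformly positive on $\overline\Omega$.

By (R1) and (R2), $\langle b,\mathcal Ab\rangle>0$ for every nonzero $b\in\mathcal B(0)$. A positive definite compact perturbation of a coercive form is coercive, so $\mathcal A$ is coercive on $\mathcal B(0)$. Solving the Neumann problem gives an element of $\mathcal B(f)$ of norm $\lesssim\|f\|$. Therefore $\langle b,\mathcal Ab\rangle$ has a unique minimizer $b_f$ on $\mathcal B(f)$, and $b_f$ is linear and $L^2$-bounded in $f$.

The field $\mathcal Ab_f$ is orthogonal to $\mathcal B(0)$, so it is a gradient $\nabla\zeta_f$ with $\zeta_f\in H^1\cap L_0^2$. Apply (F2) with $B=\rho A^{-1}$ and

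$$\Phi=Ab_f=\nabla\zeta_f+\mathcal Kb_f.$$

Here $\operatorname{curl}\Phi=\operatorname{curl}\mathcal Kb_f$, and $B\Phi=\rho b_f$ has divergence $-\rho f$ and zero normal trace. We obtain $\|b_f\|_{H^1}+\|\zeta_f\|_{H^2}\lesssim\|f\|$.

The identity $\langle f',Sf\rangle=\langle b_{f'},\mathcal Ab_f\rangle$ shows that $S$ is self-adjoint. It also gives (1), because adding an element of $\mathfrak g$ to $b$ changes neither $\mathcal E(b)$ nor the constraint. By (1), $S$ commutes with $G$, and $Sf=0$ only if $\mathcal B(f)$ contains a rigid field. So the kernel has finite dimension.

The embedding $H^2\subset L^2$ has approximation numbers $O(j^{-2/d})$, which bounds $\lambda_j$. Finally, $H^2\subset C^{0,1/2}(\overline\Omega)$. Parseval's identity for the functionals $f\mapsto Sf(x)$ and $f\mapsto Sf(x)-Sf(x')$ then gives (2). ∎

## 4. Fixing the alignment

Call a pair $(\alpha,\beta)$ of probability measures on $\overline\Omega$ **$r$-close** if $W_\infty(\alpha,\mu)\le r$ and $W_\infty(\beta,\mu)\le r$. In Sections 4–6, $r$ is sufficiently small and all pairs are $r$-close.

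For $\pi\in\Pi(\alpha,\beta)$ write $v=x-y$, $v'=x'-y'$ and $\|v\|_p=\|v\|_{L^p(\pi)}$. To single out the alignment near the identity, define

$$
P(\pi)=\sum_a\Big(\int\kappa_a(x)\cdot v\,d\pi\Big)^2,\qquad J=Q+P+\|v\|_2^4,\qquad D_*(\alpha,\beta)=\min_{\Pi(\alpha,\beta)}J.
$$

Skew symmetry gives $\kappa_a(x)\cdot v=\kappa_a(y)\cdot v$, so $D_*$ is symmetric in its arguments. In the Wasserstein case put $J=\|v\|_2^2$ and $D_*=W_2^2$. Lemma 2 is then not needed, and Lemma 3 is trivial.

The expression $|x-x'|^2-|y-x'|^2$ is affine in $x'$, with gradient $-2v$. Its absolute value is $\lesssim|\omega(x-x')-\omega(y-x')|$. The covariance of $\alpha$ is uniformly positive, so

$$\int(\omega(x-x')-\omega(y-x'))^2d\alpha(x')\gtrsim|v|^2.$$

Since $\omega$ is Lipschitz on bounded sets, it follows that for all $x,y\in\overline\Omega$ and every measurable set $E$ of pairs $(x',y')$,

$$
(c_0-C\pi(E^c))|v|^2-C\int_E|v'|^2d\pi\ \le\ \int\Delta^2d\pi(x',y')\ \le\ C(|v|^2+\|v\|_2^2),\tag3
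$$

where $c_0>0$.

**Lemma 2.** *There is $\delta>0$ such that $r\le\delta$ and $\|v\|_2\le\delta$ imply $\|v\|_2^2\lesssim Q(\pi)+P(\pi)+r^2$.*

*Proof.* Otherwise there is a sequence of plans with $s=\|v\|_2\to0$ and $Q+P+r^2=o(s^2)$. Along a subsequence, the law of $(x,w)=(x,v/s)$ converges weakly to a measure $\Theta$ with first marginal $\mu$. The variables $w$ are bounded in $L^2$, hence uniformly integrable.

Away from $x=x'$, we have $\Delta/s\to e(x,x')\cdot(w-w')$ locally uniformly. Since $Q=o(s^2)$, this limit vanishes $\Theta\otimes\Theta$-almost everywhere. By (R1), $w=b(x)$ under $\Theta$, for a rigid field $b$.

For smooth $h$,
$$\int\nabla h(x)\cdot v\,d\pi=\int h\,d(\alpha-\beta)+O(s^2)=o(s).$$
So $b\in\mathcal B(0)$, and $b\in\mathfrak g$ by (R2). On the other hand, $P=o(s^2)$ gives $b\perp\mathfrak g$. Thus $b=0$, and $v/s\to0$ in probability.

Now integrate (3) with $E=\{|v'|\le s\}$. This yields $Q\ge(c_0-o(1))s^2$, a contradiction. ∎

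**Lemma 3.** *Every minimizer of $J$ satisfies $\|v\|_2\lesssim r$. Moreover,*

$$0\le\min_{g\in G}D_*(\alpha,g_\#\beta)-D(\alpha,\beta)\lesssim r^4.$$

*Proof.* There is a coupling with $|v|\le2r$, so $D\le D_*\lesssim r^2$. A minimizer of $J$ therefore has $\|v\|_2^4\lesssim r^2$, and Lemma 2 applies to it. This proves the first claim. The lower bound in the display follows from $J\ge Q$ and the invariance of $D$.

For the upper bound, let $\pi$ minimize $Q$, and choose $g\in G$ minimizing $\int|x-gy|^2d\pi$. This minimum tends to zero uniformly as $r\to0$. Indeed, any weak limit of such plans is a self-coupling of $\mu$ with $Q=0$, so it is carried by the graph of an element of $G$.

Replace $y$ by $gy$. The pair remains $r$-close and $Q$ is unchanged. Differentiating along $\exp(t\kappa_a)$ gives $P=0$. Lemma 2 then gives $\|v\|_2\lesssim r$, so $J=Q+O(r^4)$. ∎

## 5. Higher integrability of displacements

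By gluing, extend any $\pi\in\Pi(\alpha,\beta)$ to a law of $(x,y,\tilde x,\tilde y)$ with

$$\tilde x\sim\mu,\qquad \tilde y\sim\mu,\qquad |x-\tilde x|\le r,\qquad |y-\tilde y|\le r.$$

We keep the name $\pi$ for this extension.

**Lemma 4.** *There is $\eta\in(0,1/10]$ such that every minimizer of $J$ satisfies*

$$\|v\|_\infty\lesssim r^{2/5},\qquad\|v\|_4^2\lesssim r^{3/2+\eta}.$$

The gain $\eta>0$ is essential, because $r^{3/2}$ will be of order $n^{-1/2}$ up to logarithms.

*Proof.* **Step 1: a potential.** The functional $J$ is the double integral of a symmetric continuous kernel. By first-order optimality, a minimizer $\pi$ is an optimal transport plan for the cost

$$c(x,y)=\int\Big[\Delta^2+\sum_a(\kappa_a(x)\cdot v)(\kappa_a(x')\cdot v')+|v|^2|v'|^2\Big]d\pi(x',y').$$

In the Wasserstein case, $c=|v|^2$. By (3) and Lemma 3,

$$C^{-1}|x-y|^2-Cr^2\le c(x,y)\le C(|x-y|^2+r^2)\quad\text{on }\overline\Omega\times\overline\Omega.$$

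By Kantorovich duality there are continuous $\psi_1,\psi_2$ with $\psi_1(x)-\psi_2(y)\le c(x,y)$, and with equality $\pi$-a.s. For a large constant $L$, define the Lipschitz function

$$F(z)=\min_{y\in\overline\Omega}\{\psi_2(y)+L|z-y|^2\}.$$

Then $F(\tilde y)\le\psi_2(y)+Lr^2$. If $y^*$ attains the minimum at $\tilde x$, then

$$F(\tilde x)\ge\psi_1(x)-c(x,y^*)+L|\tilde x-y^*|^2\ge\psi_1(x)+|\tilde x-y^*|^2-Cr^2.$$

Also $\nabla F(\tilde x)=2L(\tilde x-y^*)$ almost surely. With $u=\tilde x-\tilde y$ we obtain

$$
|u|^2+|\nabla F(\tilde x)|^2\le C\big(F(\tilde x)-F(\tilde y)\big)+Cr^2\qquad\pi\text{-a.s.}\tag4
$$

Since $|u-v|\le2r$, it suffices to estimate $u$. Normalize $F$ so that $\int F\,d\mu=0$. The variables $\tilde x$ and $\tilde y$ have the same law, so integrating (4) gives $\|\nabla F\|_{L^2(\mu)}\lesssim r$. The Sobolev–Poincaré inequality then gives $\|F\|_{L^6(\mu)}\lesssim r$.

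**Step 2: the supremum.** Let $s=\sup_\Omega|F|\lesssim1$, and suppose $s\ge r^2$. By (4), $F$ is $C\sqrt s$-Lipschitz on $\Omega$. So $|F|\ge s/2$ on a set of measure $\gtrsim s^{d/2}\gtrsim s^{3/2}$, and hence $s^{15/2}\lesssim r^6$. In every case $s\lesssim r^{4/5}$, and (4) gives $|u|\lesssim r^{2/5}$.

**Step 3: the sixth moment.** Put
$$W=F(\tilde x)^2+F(\tilde x)F(\tilde y)+F(\tilde y)^2\ \ge\ \tfrac14\big(F(\tilde x)-F(\tilde y)\big)^2.$$
Multiply (4) by $W$ and integrate. The term $F(\tilde x)^3-F(\tilde y)^3$ has integral zero, so
$$\int|u|^2W\,d\pi\lesssim r^2\int W\,d\pi\lesssim r^4.$$
By (4), $|u|^4\lesssim W+r^4$. Therefore

$$\int|u|^6d\pi\lesssim r^4.\tag5$$

**Step 4: a sharp moment of order above two.** We prove a Meyers-type estimate by Lipschitz truncation, in the spirit of Lewis [21]. Let $M=\mathcal M(|\nabla F|1_\Omega)$ and $t\ge r$. By (F3), some $Ct$-Lipschitz function $F_t$ agrees with $F$ on $\Omega\cap\{M\le t\}$.

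Let $E_t=\{M(\tilde x)>t\text{ or }M(\tilde y)>t\}$. The variable $(F-F_t)(\tilde x)-(F-F_t)(\tilde y)$ has integral zero and vanishes outside $E_t$. Hence

$$\int_{E_t}\big(F(\tilde x)-F(\tilde y)\big)d\pi\le Ct\int_{E_t}|u|\,d\pi.$$

Integrate (4) over $E_t$ and use Young's inequality. This gives

$$\int_{\{M>t\}}|\nabla F|^2d\mu\le Ct^2\mu(M>t).$$

Multiply by $\varepsilon t^{\varepsilon-1}$ and integrate over $t>r$. Since $M\ge|\nabla F|$ a.e., the maximal inequality gives

$$\int|\nabla F|^{2+\varepsilon}d\mu\le r^\varepsilon\int|\nabla F|^2d\mu+C\varepsilon\int|\nabla F|^{2+\varepsilon}d\mu,$$

with $C$ independent of $\varepsilon\in(0,1]$. Fix $\varepsilon$ so that $C\varepsilon\le1/2$. Then $\nabla F$, and hence $M$, has $L^{2+\varepsilon}(\mu)$ norm $\lesssim r$.

By (4) and (F3), $|u|\lesssim M(\tilde x)+M(\tilde y)+r$. Thus $\int|u|^{2+\varepsilon}d\pi\lesssim r^{2+\varepsilon}$. Interpolating with (5), with $\vartheta=2/(4-\varepsilon)>1/2$, we get

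$$\int|u|^4d\pi\lesssim r^{(2+\varepsilon)\vartheta+4(1-\vartheta)}=r^{2+2\vartheta}.$$

Take $\eta=\min(\vartheta-\frac12,\frac1{10})$. ∎

## 6. The response to moving a whole sample

Put $\ell=r^{3/5}$. Extend $b_f$ and $\zeta_f$ to $\mathbb R^d$ by bounded linear Sobolev extension operators. Mollify the extensions at scale $\ell$, and call the results $b_f^\ell$ and $\zeta_f^\ell$. For $\|f\|\le1$, Lemma 1 and the embeddings $H^1\subset L^6$ and $H^2\subset C^{0,1/2}$ give

$$
\|b_f^\ell\|_\infty\lesssim\ell^{-1/2},\qquad\|b_f^\ell-b_f\|_{L^2}+\|\nabla\zeta_f^\ell-\nabla\zeta_f\|_{L^2}\lesssim\ell,\qquad\|\zeta_f^\ell-\zeta_f\|_\infty\lesssim\ell^{1/2}.\tag6
$$

Let $\alpha=\frac1n\sum\delta_{x_i}$. Write plans as $\frac1n\sum\delta_{x_i}\otimes\beta_i$, where the $\beta_i$ are probability measures with average $\beta$. For fixed $(\beta_i)$, $J$ is $C/n$-Lipschitz in each $x_i$. The same therefore holds for $D_*$. So, whether or not the pair is $r$-close, the vectors

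$$w_i=n\nabla_{x_i}D_*(\alpha,\beta)$$

exist for almost every configuration and satisfy $|w_i|\le C$.

**Lemma 5.** *Suppose $(\alpha,\beta)$ is $r$-close, the points $x_i\in\Omega$ are distinct, and $D_*$ is differentiable at $(x_1,\dots,x_n)$. Then*
$$\max_i|w_i|\lesssim r^{2/5},\qquad \frac1n\sum_i|w_i|^2\lesssim r^2,$$
*and*

$$
\sup_{\|f\|\le1}\Big|\frac1n\sum_ib_f^\ell(x_i)\cdot w_i-2\int\zeta_f^\ell\,d(\alpha-\beta)\Big|\lesssim r^{3/2+\eta}.\tag7
$$

*Proof.* Freeze $(\beta_i)$ at a minimizer $\pi$. Then $J$ is a differentiable function of the points that touches $D_*$ from above, so the two gradients agree. Hence, for any field $b$,

$$
\begin{aligned}
\frac1n\sum_i b(x_i)\cdot w_i={}&4\iint\Delta\,e(x,x')\cdot b(x)\,d\pi\,d\pi\\
&+2\sum_a\int\kappa_a(x)\cdot v\,d\pi\int\kappa_a(y)\cdot b(x)\,d\pi+4\|v\|_2^2\int v\cdot b(x)\,d\pi .
\end{aligned}\tag8
$$

In the Wasserstein case the right side is $2\int v\cdot b(x)\,d\pi$. In both cases $|w_i|\lesssim\int|x_i-y|\,d\beta_i+r$. The first two claims now follow from Lemmas 3 and 4.

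Fix $\|f\|\le1$ and drop the subscript $f$. Since $r\le\ell$, we have $|b^\ell(x)-b^\ell(\tilde x)|\lesssim r\,\mathcal M|\nabla b|(\tilde x)$, and similarly for $\nabla\zeta^\ell$. Together with (6) this gives

$$
\|b^\ell(x)-b(\tilde x)\|_{L^2(\pi)}+\|\nabla\zeta^\ell(x)-\nabla\zeta(\tilde x)\|_{L^2(\pi)}\lesssim\ell.\tag9
$$

On bounded sets and for $z\neq0$,

$$|\nabla\omega(z+h)-\nabla\omega(z)|\lesssim\frac{|h|}{|z|},\qquad|\omega(z+h)-\omega(z)-\nabla\omega(z)\cdot h|\lesssim\frac{|h|^2}{|z|}.$$

These follow from Taylor's formula if $|h|\le|z|/2$, and from the boundedness of $\nabla\omega$ otherwise. Apply them at $z=\tilde x-\tilde x'$, and write $\tilde e=e(\tilde x,\tilde x')$. We get

$$
\big|\Delta\,e(x,x')-(\tilde e\cdot(v-v'))\,\tilde e\big|\lesssim\frac{|v|^2+|v'|^2+r^2}{|\tilde x-\tilde x'|}.
$$

The kernel $1/|\tilde x-\tilde x'|$ is bounded on $L^2(\pi)$ by Schur's test. Using also (9), the first term of (8) for the field $b^\ell$ equals

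$$4\iint(\tilde e\cdot(v-v'))(\tilde e\cdot b(\tilde x))\,d\pi\,d\pi+O(\|v\|_4^2+r\ell).$$

By symmetry, the main term here equals $4\iint(\tilde e\cdot v)\,\tilde e\cdot(b(\tilde x)-b(\tilde x'))\,d\pi\,d\pi$.

The second term of (8) is $2\sum_a\langle\kappa_a,b\rangle\int\kappa_a(\tilde x)\cdot v\,d\pi+O(r\ell)$. The third is $O(r^3)$. So, up to an error $O(\|v\|_4^2+r\ell)$, the sum in (7) equals

$$
2\int v\cdot\mathcal Ab(\tilde x)\,d\pi=2\int v\cdot\nabla\zeta(\tilde x)\,d\pi=2\int v\cdot\nabla\zeta^\ell(x)\,d\pi+O(r\ell).
$$

In the Wasserstein case the same conclusion follows directly from (9).

Finally, $\mathcal M|\nabla^2\zeta^\ell|(x)\lesssim\mathcal M|\nabla^2\zeta|(\tilde x)$ because $|x-\tilde x|\le\ell$, and likewise at $y$. By (F3), the Cauchy–Schwarz inequality and the maximal inequality,

$$\Big|\int v\cdot\nabla\zeta^\ell(x)\,d\pi-\int\zeta^\ell d(\alpha-\beta)\Big|\lesssim\|v\|_4^2.$$

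Since $r\ell=r^{8/5}$, Lemma 4 gives (7). ∎

## 7. The martingale approximation

Now take $\nu=\mu$, and set

$$r=n^{-1/3}\log n,\qquad\tau=n^{-1/100},\qquad I_\tau=\{j:\lambda_j>\tau\}.$$

Lemma 1 gives

$$
|I_\tau|\lesssim\tau^{-3/2},\qquad\sum_{j\notin I_\tau}\lambda_j^2\lesssim\tau^{1/2},\qquad\sup_x\sum_{j\in I_\tau}\varphi_j(x)^2\lesssim\tau^{-2}.\tag{10}
$$

Define $S_\tau f=\sum_{j\in I_\tau}\lambda_j\langle f,\varphi_j\rangle\varphi_j$, the centring $a_n=\mathbb ED_*(\mu_n,\nu_m)$, and

$$
\Xi_n(g)=\sum_{j\in I_\tau}\lambda_j\Big[N\Big(\int\varphi_j\,d(\mu_n-g_\#\nu_m)\Big)^2-1\Big].
$$

**Proposition 6.** *There is $\eta_2>0$ such that for every $q<\infty$,*

$$\big\|N(D_*(\mu_n,\nu_m)-a_n)-\Xi_n(\mathrm{id})\big\|_{L^q(\mathbb P)}\lesssim n^{-\eta_2}.$$

*Proof.* We may assume $q\ge15$. By (F1), the pair $(\mu_n,\nu_m)$ is $r$-close outside an event whose probability decays faster than every power of $n$. On that event the three quantities in Lemma 5 are still $O(\ell^{-1/2})$. So all three bounds of Lemma 5 hold in $L^q(\mathbb P)$. By the symmetry of $D_*$, they hold for either sample.

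**Step 1: the increments.** Reveal $X_1,\dots,X_n$ one at a time, and then $Y_1,\dots,Y_m$ if $m<\infty$. Fix one step of this process and use the following notation.

* The current sample is $Z_1,\dots,Z_p$, with $p\in\{n,m\}$, and the step reveals $Z_i$.
* $k=p-i+1$ points of the current sample are unrevealed before the step.
* $\mathbb E'$ is conditional expectation given all previously revealed points.
* $\sigma$ is the empirical measure of the current sample minus that of the other sample.
* $w_l=p\nabla_{Z_l}D_*$.

The martingale increment of $D_*$ is $h(Z_i)/p$, where

$$h(z)=p\big(\mathbb E'[D_*\mid Z_i=z]-\mathbb E'D_*\big).$$

The function $h$ is Lipschitz, has $\mu$-mean zero, and satisfies $\nabla h(Z_i)=\mathbb E'[w_i\mid Z_i]$.

The increment of the centred variable $\Xi_n(\mathrm{id})/N$ is

$$
\frac{h_0(Z_i)}p+\frac1{p^2}\sum_{j\in I_\tau}\lambda_j(\varphi_j(Z_i)^2-1),\qquad\text{where}\quad h_0=2\sum_{j\in I_\tau}\lambda_j\Big(\mathbb E'\!\int\varphi_j\,d\sigma\Big)\varphi_j.
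$$

The second terms are independent and centred, and they are $O(\tau^{-1}p^{-2})$ by (2). Their sum over all steps is $O(\tau^{-1}n^{-3/2})$ in $L^q(\mathbb P)$, which is negligible. It remains to bound the martingale with increments $(h-h_0)(Z_i)/p$.

**Step 2: identifying $h$.** Define linear functionals on $L_0^2$ by $V_l(f)=b_f^\ell(Z_l)\cdot w_l$. Given the past, the pairs $(Z_l,w_l)$ with $l\ge i$ are exchangeable. Hence

$$\int b_f^\ell\cdot\nabla h\,d\mu=\mathbb E'V_i(f)=\mathbb E'\,\frac1k\sum_{l\ge i}V_l(f).$$

We also have $\langle h,f\rangle=\int b_f\cdot\nabla h\,d\mu$, because $b_f\in\mathcal B(f)$, and $\langle h_0,f\rangle=2\,\mathbb E'\int S_\tau f\,d\sigma$. Consequently $\langle h-h_0,f\rangle=T_1(f)+T_2(f)+T_3(f)+T_4(f)$, where

$$
\begin{aligned}
T_1(f)&=\int(b_f-b_f^\ell)\cdot\nabla h\,d\mu,\\
T_2(f)&=\mathbb E'\Big[\frac1k\sum_{l\ge i}V_l(f)-\frac1p\sum_{l=1}^pV_l(f)\Big],\\
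T_3(f)&=\mathbb E'\Big[\frac1p\sum_{l=1}^pV_l(f)-2\int\zeta_f^\ell\,d\sigma\Big],\\
T_4(f)&=2\,\mathbb E'\int(\zeta_f^\ell-S_\tau f)\,d\sigma .
\end{aligned}
$$

We bound the $L^q(\mathbb P)$ norm of the Hilbert space norm of each functional. Conditional expectation is a contraction for this norm.

*The term $T_1$.* Exchangeability gives
$$\|\nabla h\|_{L^2(\mu)}^2\le\mathbb E'|w_i|^2\le\frac pk\,\mathbb E'\,\frac1p\sum_{l=1}^p|w_l|^2.$$
By (6) and Lemma 5, $T_1$ has norm $\lesssim\ell r\sqrt{p/k}$.

*The term $T_2$.* Drop $\mathbb E'$, and condition instead on the two unordered samples. They determine the unordered list of the $V_l$, and $(V_l)_{l\ge i}$ is a sample without replacement from this list. By (6) and Lemma 5, $\max_l\|V_l\|\lesssim\ell^{-1/2}r^{2/5}=r^{1/10}$ in $L^q(\mathbb P)$. By (F4), $T_2$ has norm $\lesssim r^{1/10}/\sqrt k$.

*The term $T_3$.* By (7), it has norm $\lesssim r^{3/2+\eta}$.

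*The term $T_4$.* Let $\Gamma(x)$ be the functional $f\mapsto\zeta_f^\ell(x)-S_\tau f(x)$. By (2), (6) and (10),
$$\sup_x\|\Gamma(x)\|\lesssim1,\qquad\int\|\Gamma\|^2d\mu\lesssim\ell+\tau^{1/2}\lesssim\tau^{1/2}.$$
Apply (F4) to $\int\Gamma\,d(\mu_n-\mu)$ and to $\int\Gamma\,d(\nu_m-\mu)$. It follows that $T_4$ has norm $\lesssim n^{-1/2}\tau^{1/4}+n^{-1+1/q}$.

Since $p\ge n$ and $r^{3/2}=n^{-1/2}(\log n)^{3/2}$, these four bounds give some $\eta_1>0$ with

$$
\big\|\,\|h-h_0\|_{L^2(\mu)}\big\|_{L^q(\mathbb P)}\lesssim n^{-1/2-\eta_1}\sqrt{p/k}.\tag{11}
$$

**Step 3: summing the increments.** Apply (F4) to the steps belonging to one sample. By (11) and Minkowski's inequality, the conditional variance term is

$$\lesssim\Big(\sum_{k=1}^p\frac1{p^2}\,n^{-1-2\eta_1}\,\frac pk\Big)^{1/2}\lesssim n^{-1/2-\eta_1}\Big(\frac{\log p}p\Big)^{1/2}\lesssim n^{-1-\eta_1}\sqrt{\log n}.$$

For the other term, the $L^q$ Poincaré inequality on $\Omega$ gives
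$$\mathbb E|h(Z_i)|^q\lesssim\mathbb E|\nabla h(Z_i)|^q\le\mathbb E|w_i|^q\lesssim r^{2q/5}.$$
By (2), (10) and (F4), $\|h_0(Z_i)\|_{L^q(\mathbb P)}\lesssim\tau^{-1}n^{-1/2}\lesssim r^{2/5}$. So this term is

$$\lesssim p^{-1+1/q}r^{2/5}\lesssim n^{-1-1/15}\log n.$$

Adding the contributions of the two samples and multiplying by $N\le n$ proves the proposition. ∎

## 8. Proof of Theorems 1 and 2

**Uniformity over symmetries.** Put

$$R(g)=N\big(D_*(\mu_n,g_\#\nu_m)-a_n\big)-\Xi_n(g).$$

For each $g\in G$, $R(g)$ has the same law as $R(\mathrm{id})$. The kernel of $J$ is Lipschitz, so (2) and (10) give the deterministic bound $|R(g)-R(g')|\lesssim n^2|g-g'|^{1/2}$.

Since $\dim G\le3$, the group has an $n^{-6}$-net with $O(n^{18})$ points. Proposition 6 therefore gives
$$\big\|\sup_G|R|\,\big\|_{L^q(\mathbb P)}\lesssim n^{18/q-\eta_2}+n^{-1},$$
which tends to zero if $q$ is large. By Lemma 3, (F1) and $Nr^4\to0$,

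$$
N\big(D(\mu_n,\nu_m)-a_n\big)-\min_G\Xi_n\longrightarrow0\quad\text{in }L^2(\mathbb P).\tag{12}
$$

**The limiting process.** Let $\Xi^\tau$ be the series for $\Xi$ restricted to $j\in I_\tau$. The group $G$ acts orthogonally on each eigenspace of $S$. So, after expanding the squares, only the cross term $\sum\lambda_j\xi(\varphi_j)\xi'(\varphi_j\circ g)$ depends on $g$. The other two terms converge in $L^2(\mathbb P)$ as $\tau\to0$, because $\sum\lambda_j^2<\infty$.

For $\tau'<\tau$, let $U(g)$ be the part of the cross term with $j\in I_{\tau'}\setminus I_\tau$. By (2) and (10), $\mathbb EU(g)^2\lesssim\tau^{1/2}$ and

$$\mathbb E|U(g)-U(g')|^2\lesssim\min(\tau^{1/2},|g-g'|)\le\tau^{1/4}|g-g'|^{1/2}.$$

All moments of a second-order Gaussian chaos are equivalent. Kolmogorov's continuity criterion thus gives $\|\sup_G|U|\|_{L^2(\mathbb P)}\lesssim\tau^{1/8}$. Hence $\Xi^\tau\to\Xi$ in $L^2(\mathbb P;C(G))$. This remains true if $\theta$ is replaced by $\theta_n$ in $\Xi^\tau$.

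**Gaussian approximation.** The process $\Xi_n$ is a quadratic function of the two independent vectors

$$\mathbf x=\Big(\sqrt n\int\varphi_j\,d\mu_n\Big)_{j\in I_\tau},\qquad \mathbf y=\Big(\sqrt m\int\varphi_j\,d\nu_m\Big)_{j\in I_\tau}.$$

The element $g$ acts on $\mathbf y$ by an orthogonal matrix, and $\mathbf y$ is absent if $m=\infty$.

Use (F5) with $\delta=n^{-1/12}$. By (10), $\varepsilon\lesssim n^{-1/4}\tau^{-9/2}$. So each vector can be coupled, independently, to a standard Gaussian vector that lies within $3n^{-1/12}$ of it outside an event of probability $O(n^{-1/5})$.

All these vectors have $L^8(\mathbb P)$ norm $O(1/\tau)$. The coupling errors are therefore $O(\tau^{-1}n^{-1/40})$ in $L^4(\mathbb P)$. Substituting the Gaussian vectors turns $\Xi_n$ into a copy of $\Xi^\tau$ with parameter $\theta_n$. The error in $L^2(\mathbb P;C(G))$ is $O(\tau^{-2}n^{-1/40})=o(1)$.

Combining this with (12),

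$$
N\big(D(\mu_n,\nu_m)-a_n\big)\Rightarrow\min_G\Xi,\tag{13}
$$

with convergence of the first two moments. Subtracting the means gives the stated limit laws and the convergence of variances.

For nondegeneracy, shift $\xi(\varphi_1)$ by $t$. The shifted Gaussian law is equivalent to the original one, and $\min_G\Xi$ tends to $+\infty$ as $t\to\infty$. So the limit law is unbounded above, and in particular is not a point mass. ∎

For a fixed bounded $f\in L_0^2$, we may append $\sqrt n\int f\,d\mu_n$ to $\mathbf x$ and $\sqrt m\int f\,d\nu_m$ to $\mathbf y$ before using (F5). So (13) holds jointly with the convergence of these two variables to $\xi(f)$ and $\xi'(f)$. We use this in Section 10.

## 9. Proof of Theorem 3

We reduce to Kantorovich duality. The comparison below is related to the local duality of [5], but it also identifies the limiting potentials. The remaining empirical process argument follows the approach of [22] for linear transport.

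**A comparison inequality.** Let $\Omega'$ be the domain of $\nu$. On $\overline\Omega\times\overline{\Omega'}$ consider the kernels $k=\Delta^2$ and $k_0(z,z')=\exp(-|z-z'|^2)$. For a signed measure $\sigma$ write $k\sigma=\int k(\cdot,z')\,d\sigma(z')$, and similarly for $k_0$. Put $\|\sigma\|_0^2=\int k_0\sigma\,d\sigma$, which is positive unless $\sigma=0$.

Let $\pi\in\Pi(\alpha,\beta)$, and let $(\alpha',\beta')$ be another pair of marginals. Choose $\pi'\in\Pi(\alpha',\beta')$ minimizing

$$\Psi(\pi')=\tfrac12Q(\pi')+\int k\pi\,d\pi'+\tfrac12\|\pi'-\pi\|_0^2.$$

By first-order optimality, $\pi'$ is an optimal transport plan for the cost $c=k(\pi+\pi')+k_0(\pi'-\pi)$. This cost satisfies
$$\int c\,d(\pi'-\pi)=Q(\pi')-Q(\pi)+\|\pi'-\pi\|_0^2.$$
Let $(\psi,\chi)$ be mutually $c$-conjugate optimal potentials for $\pi'$. Then $\psi(x)+\chi(y)\le c(x,y)$, with equality $\pi'$-a.s. Therefore

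$$
D(\alpha',\beta')-Q(\pi)\le\int\psi\,d(\alpha'-\alpha)+\int\chi\,d(\beta'-\beta).\tag{14}
$$

**The potentials lie in Donsker classes.** For $t\ge0$ we have $(\omega-t)^2=\omega^2-2t\omega+t^2$. Here $\omega^2$ is locally $C^{1,1}$ and $\omega$ is convex. So $c$ is Lipschitz and semiconcave in each variable on fixed cubes containing the supports, with uniform constants.

The $c$-transform formulas extend $\psi$ and $\chi$ to these cubes with the same properties. Up to additive constants, the potentials therefore lie in fixed classes that are compact in the sup norm. By Bronshtein's theorem [23, Corollary 2.7.10], these classes have entropy $O(\varepsilon^{-3/2})$, so they are Donsker.

By Skorokhod representation, we may assume that $\sqrt n(\mu_n-\mu)\to\xi$ and $\sqrt m(\nu_m-\nu)\to\xi'$ almost surely, uniformly on these classes. Here the limits are continuous and are extended by zero on constants.

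**Uniqueness and stability.** Let $\pi^*$ be optimal for $D(\mu,\nu)$. It is then an optimal transport plan for $c_{\pi^*}=2k\pi^*$. This cost is differentiable in $x$, because $\mu$ has no atoms. Any optimal conjugate pair satisfies $\nabla\psi(x)=\nabla_xc_{\pi^*}(x,y)$ for $\pi^*$-a.e. $(x,y)$. Since $\Omega$ is connected, this determines $\psi$ up to a constant. Equality on the support of $\pi^*$ then determines $\chi$.

Now suppose that $(\alpha,\beta)$ and $(\alpha',\beta')$ both converge weakly to $(\mu,\nu)$, and that $\pi\to\pi^*$. Each of the three terms of the limiting functional $\Psi$ is minimized on $\Pi(\mu,\nu)$ by $\pi^*$, and the last term only by $\pi^*$. By gluing, $\pi^*$ is a limit of plans in $\Pi(\alpha',\beta')$. Hence $\pi'\to\pi^*$, and $c\to c_{\pi^*}$ uniformly. By compactness and uniqueness, $(\psi,\chi)\to(\psi_{\pi^*},\chi_{\pi^*})$ uniformly on the supports, modulo constants.

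**Conclusion.** Write
$$L_n=\sqrt N\big(D(\mu_n,\nu_m)-D(\mu,\nu)\big),\qquad L(\pi)=\sqrt{1-\theta}\,\xi(\psi_\pi)+\sqrt\theta\,\xi'(\chi_\pi).$$

First apply (14) with $\pi=\pi^*$ and $(\alpha',\beta')=(\mu_n,\nu_m)$. This gives $\limsup L_n\le L(\pi^*)$ for every optimal $\pi^*$.

Next apply (14) with $\pi$ optimal for $(\mu_n,\nu_m)$ and with $(\alpha',\beta')=(\mu,\nu)$. Pass to a subsequence along which $L_n$ tends to its lower limit and $\pi$ converges. The limit $\pi^*$ is optimal, because $D$ and $Q$ are weakly continuous. We obtain $\liminf L_n\ge L(\pi^*)$.

Thus the minimum of $L$ over optimal plans is attained, and $L_n$ converges to it. ∎

## 10. Proof of Corollary 4

Under the null, the distance matrices of the $2K$ blocks are i.i.d. The permutation p-value is therefore valid.

Call a pair of blocks *mixed* if they come from different objects. Suppose $D$ is larger on every mixed pair than on every other pair. Then $A_0$ and its complement are the only maximizers of $T$, the p-value is $2/\binom{2K}K$, and the test rejects.

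Under a fixed alternative, the values on mixed pairs tend to $D(\mu,\nu)>0$ and the others tend to zero. This proves consistency.

Now let $\nu=(1+tf/\sqrt n)\mu$. Under the null, the log-likelihood ratio of a block $Y_1,\dots,Y_n$ is
$$tn^{-1/2}\sum_if(Y_i)-\tfrac12t^2\|f\|^2+o_{\mathbb P}(1).$$
Combine the joint form of (13) with Le Cam's third lemma. It follows that (13) remains valid for every pair of blocks, with the same $a_n$ and with $\theta=1/2$. The only change is that the Gaussian process of each $\nu$-block is shifted by $t\langle f,\cdot\rangle$.

For a pair that is not mixed, the shifts are absent or cancel at $g=\mathrm{id}$. The limit is then at most $\Xi(\mathrm{id})$, for every $t$.

For a mixed pair, expand the square and use that $S$ commutes with $G$. The limit is at least

$$
\min_G\Xi-t\|f\|\Big[\Big(\sum_j\lambda_j^2\xi(\varphi_j)^2\Big)^{1/2}+\Big(\sum_j\lambda_j^2\xi'(\varphi_j)^2\Big)^{1/2}\Big]+\frac{t^2}2\langle f,Sf\rangle.
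$$

Both sums are almost surely finite, and $\langle f,Sf\rangle>0$. Let $n\to\infty$ and then $t\to\infty$, and take a union bound over the finitely many pairs. With probability tending to one, $N(D-a_n)$ exceeds $t$ on every mixed pair and is below $t$ on every other pair. On this event the test rejects. ∎
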